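\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\id{{\rm id}}

\begin{document}
\title{Smooth conjugacy and conjugacies of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth diffeomorphisms of a closed manifold that are $C^k$ conjugate for every finite $k$ need not be smoothly conjugate. In dimension at least three, smooth conjugacy of such pairs is a complete analytic relation, so it is not Borel. We also classify, in terms of centralizers, the smooth conjugacy classes that agree with a given one in all finite orders. There is either one such class or continuum many, and both cases occur on every closed manifold. The same results hold for vector fields.
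\end{abstract}

\maketitle

\section{Introduction}

Two smooth dynamical systems can be compared by asking for one $C^\infty$ conjugacy, or for a $C^k$ conjugacy for each finite $k$ separately. The analogous two requirements for power series are equivalent, by a theorem of Zaitsev \cite{Z}. They are also equivalent for Anosov diffeomorphisms, since de la Llave \cite{L} showed that a sufficiently differentiable conjugacy between these is smooth. For germs at a non-hyperbolic fixed point, the $C^k$ conjugacies may exist only on neighborhoods that shrink as $k$ grows, as in the theorem of Takens \cite{T}. On a closed manifold nothing can shrink, and the question is whether the two requirements then agree.

This question bears on the classification problem for diffeomorphisms. Foreman, Rudolph and Weiss \cite{FRW} proved that isomorphism of ergodic transformations is not a Borel relation. Foreman and Gorodetski \cite{FG} proved the same for topological conjugacy of diffeomorphisms in dimension at least five; see \cite{F} for a survey. For differentiable conjugacies the situation is different. Kunde showed that they have no complete numerical invariants even on the circle, but conjugacy of all finite orders is Borel by compactness (Proposition~\ref{borel}). To our knowledge, it was not known whether smooth conjugacy is Borel.

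We show that it is not, on any closed manifold of dimension at least three, even among pairs that are conjugate of all finite orders (Theorem~\ref{A}). We also determine how a class of finite order conjugacy splits into smooth classes (Theorem~\ref{main}). The example in \S\ref{example} shows that such splitting occurs in every dimension. We do not decide whether smooth conjugacy is Borel in dimensions one and two.

\section{Preliminaries}\label{prelim}

Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge1$. For $1\le k\le\infty$, let $D^k$ be the group of its $C^k$ diffeomorphisms with the $C^k$ topology.

\subsection{Conjugacies}
Let $f=(f_\alpha)_{\alpha\in A}$ and $g=(g_\alpha)_{\alpha\in A}$ be families of smooth self-maps of $M$.
\begin{enumerate}
\item A {\em $C^k$ conjugacy} from $f$ to $g$ is an element $h\in D^k$ with $g_\alpha=hf_\alpha h^{-1}$ for all $\alpha$. For $k=\infty$ we call it a {\em smooth conjugacy}.
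\item The families are {\em conjugate of all finite orders} if a $C^k$ conjugacy exists for each $k<\infty$.
\item The classes of these two equivalence relations are called {\em smooth classes} and {\em finite order classes}.
\end{enumerate}
A vector field is identified with the family of maps forming its flow. A $C^k$ conjugacy carries a smooth vector field to a $C^{k-1}$ one. Hence the finite order class of a smooth vector field consists of smooth vector fields.

\subsection{Trees and analytic sets}
A {\em tree} is a set of finite sequences of nonnegative integers that is closed under taking initial segments. Trees form a compact metrizable space in the product topology. A tree is {\em ill-founded} if it contains all finite initial segments of some infinite sequence, called a {\em branch}. The ill-founded trees form a complete analytic set, which is therefore not Borel \cite[27.1]{K}. Smooth conjugacy is an analytic subset of $D^\infty\times D^\infty$, being the projection of a closed set.

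\begin{Thm}\label{A}
Let $d\ge3$. There is a continuous map $T\mapsto(f_T,g_T)$ from the space of trees to $D^\infty\times D^\infty$ such that:
\begin{enumerate}
\item[(i)] $f_T$ and $g_T$ are always conjugate of all finite orders;
\item[(ii)] $f_T$ and $g_T$ are smoothly conjugate if and only if $T$ is ill-founded.
\end{enumerate}
In particular, smooth conjugacy of diffeomorphisms of $M$ is complete analytic and not Borel. The same holds for vector fields on $M$.
\end{Thm}

Thus no Borel condition can be added to conjugacy of all finite orders so as to characterize smooth conjugacy.

\begin{Thm}\label{B}
Every finite order class consists of either one or continuum many smooth classes. On every $M$, the second case occurs for some diffeomorphism and for some vector field.
\end{Thm}

The first case occurs, for instance, for the identity. Theorem~\ref{B} follows from Theorem~\ref{main} and Proposition~\ref{ex}. Theorem~\ref{A} is proved in \S\ref{trees} and \S\ref{proofA}.

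\section{Groups of diffeomorphisms and their cosets}

We use the following standard facts (see \cite[Chapter 2]{H}). Each $D^k$ is a Polish group, it is open in $C^k(M,M)$, and $D^\infty$ is dense in it. By the Arzel\`a--Ascoli theorem, each point of $D^{k+1}$ has a neighborhood that is relatively compact in $D^k$.

\begin{Pro}\label{borel}
Conjugacy of all finite orders is an $F_{\sigma\delta}$ subset of $D^\infty\times D^\infty$.
\end{Pro}

\begin{proof}
Cover $D^{k+1}$ by countably many compact sets $K_{k,i}\subset D^k$. The pairs conjugated by an element of $K_{k,i}$ form a closed set $A_{k,i}$. The relation equals $\bigcap_k\bigcup_iA_{k,i}$.
\end{proof}

For a closed subgroup $H\subset D^1$, put $H^k:=H\cap D^k$, with the topology of $D^k$. A {\em chain} in $H$ is a decreasing sequence of cosets $C_k=p_kH^k$, $k\ge1$, with $p_k\in H$. If the groups $H^k$ stabilize, every chain has a common point. This is the mechanism used for jets in \cite{Z}. We need an approximate form of stabilization, similar to the condition of Palamodov \cite{P} for Fr\'echet spaces.

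\begin{Def}
The group $H$ is {\em almost stable} if, for every $k$ and every neighborhood $U$ of $\id$ in $D^k$, there is $l\ge k$ such that $H^l\subset UH^m$ for all $m\ge l$.
\end{Def}

By density, $D^1$ itself is almost stable, with $l=k$.

\begin{Lem}\label{meet}
If $H$ is almost stable, every chain in $H$ has nonempty intersection.
\end{Lem}

\begin{proof}
Fix a complete metric $d_k$ on each $D^k$. Choose inductively neighborhoods $W_j$ of $\id$ in $D^j$, $j\ge2$, relatively compact in $D^{j-1}$, such that
\begin{equation}\label{cauchy}
d_k(cu,c)<2^{-j}\quad\text{for } k<j,\quad c\in W_{k+1}\cdots W_{j-1},\quad u\in W_j.
\end{equation}
Here an empty product is $\{\id\}$. The choice is possible because $W_{k+1}\cdots W_{j-1}$ is relatively compact in $D^k$. Let $l_j\ge j$ be an increasing sequence such that $H^{l_j}\subset W_jH^m$ for $m\ge l_j$.

Given a chain $(C_k)$, pick $c_2\in C_{l_2}$. Once $c_j\in C_{l_j}$ is chosen, take any $c'\in C_{l_{j+1}}$. Then $c_j^{-1}c'\in H^{l_j}$, so $c_j^{-1}c'=u_jz$ with $u_j\in W_j\cap H$ and $z\in H^{l_{j+1}}$. Set $c_{j+1}:=c_ju_j\in C_{l_{j+1}}$.

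By \eqref{cauchy}, for each $k$ the elements $c_{k+1}^{-1}c_{j+1}=u_{k+1}\cdots u_j$ converge in $H^k$ as $j\to\infty$. Hence $(c_j)$ converges in $D^1$, and its limit lies in $c_{k+1}H^k=C_k$ for all $k$.
\end{proof}

Each point $z=(z_k)$ of the Polish space $\prod_kH^k$ defines a chain, by $p_k:=z_1\cdots z_{k-1}$. Every chain arises in this way.

\begin{Lem}\label{meager}
If $H$ is not almost stable, the points $z$ whose chains have nonempty intersection form a meager set.
\end{Lem}

\begin{proof}
Let $k$ and $U$ violate the definition. Choose a symmetric open neighborhood $V$ of $\id$ in $H^k$ with $V^4\subset U$. For $b$ in a countable dense subset of $H^k$, consider the closed set
\[
F_b:=\{z: z_k\cdots z_{m-1}\in\overline{bVH^m}\ \text{ for all } m>k\},
\]
with closures taken in $H^k$. If $c$ is a common point of the chain of $z$, then $z_k\cdots z_{m-1}\in p_k^{-1}cH^m$ for all $m>k$. So $z\in F_b$ whenever $p_k^{-1}c\in bV$. It remains to show that each $F_b$ has empty interior.

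Suppose $z$ is an interior point. For some $l>k$, we can then change all the coordinates $z_j$ with $j\ge l$ without leaving $F_b$. With $p:=z_k\cdots z_{l-1}$, this gives
\[
pH^l\subset\overline{bVH^m}\subset bV^2H^m\quad\text{for all } m>l.
\]
In particular, for each such $m$ we have $p\in bvH^m$ with some $v\in V^2$. Then $pH^l=bvH^l$, and so $H^l\subset V^4H^m\subset UH^m$. This contradicts the choice of $k$ and $U$.
\end{proof}

\section{Smooth classes in a finite order class}

For a family $f$, let $Z\subset D^1$ be the closed subgroup of elements commuting with all $f_\alpha$. Thus $Z^k$ is the $C^k$ centralizer of $f$. The group $Z$ acts on its chains by left translation. The orbit set is the nonabelian $\varprojlim^1Z^k$, so the next result parallels the theorems of Wilkerson \cite{W} and McGibbon--M{\o}ller \cite{MM} on spaces of the same $n$-type for all $n$.

\begin{Thm}\label{main}
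Let $f$ be a family of smooth self-maps of $M$.
\begin{enumerate}
\item[(i)] The smooth classes in the finite order class of $f$ correspond bijectively to the $Z$-orbits of chains in $Z$. The class of $f$ corresponds to the chains with nonempty intersection.
\item[(ii)] If $Z$ is almost stable, there is exactly one such class.
\item[(iii)] Otherwise there are continuum many.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $g$ be in the finite order class of $f$, and let $J^k$ be the set of $C^k$ conjugacies from $f$ to $g$. It is a left coset of $Z^k$. For $h\in J^1$, the sets $h^{-1}J^k$ form a chain. Its orbit depends only on the smooth class of $g$. It has nonempty intersection exactly when $g$ is smoothly conjugate to $f$.

Suppose $g$ and $g'$ give the same orbit. We can then choose $h\in J^1$ and $h'\in J'^1$ with $h^{-1}J^k=h'^{-1}J'^k$ for all $k$. Hence $h'h^{-1}\in J'^k(J^k)^{-1}\subset D^k$ for all $k$, so $h'h^{-1}$ is a smooth conjugacy from $g$ to $g'$.

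Next let $(p_kZ^k)$ be any chain in $Z$. Then $(p_kD^k)$ is a chain in $D^1$, and by Lemma~\ref{meet} it has a common point $h^{-1}$. This means that $h_k:=hp_k\in D^k$ for every $k$. Since $p_k$ commutes with $f_\alpha$, the map
\[
g_\alpha:=hf_\alpha h^{-1}=h_kf_\alpha h_k^{-1}
\]
is $C^k$ for every $k$, hence smooth. For this family $g$ we have $J^k=h_kZ^k$ and $h^{-1}J^k=p_kZ^k$. This proves (i). Part (ii) now follows from Lemma~\ref{meet}.

For (iii), let $P:=\prod_kZ^k$, and write $z\sim z'$ if the chains of $z,z'\in P$ lie in one orbit. Equivalently,
\begin{equation}\label{action}
z'_k=a_kz_ka_{k+1}^{-1}\quad\text{for some } a\in P\text{ and all } k.
\end{equation}
Indeed, if $a_1$ translates the first chain to the second, take $a_k:=p_k'^{-1}a_1p_k$; the converse follows by multiplying the equations \eqref{action}. Thus $\sim$ is analytic. By Lemma~\ref{meager}, the class of the identity sequence is meager. In particular, there is more than one smooth class.

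Now fix any $z\in P$, and construct $g$ and $h_k$ from its chain as above. Since $g$ has the same finite order class as $f$, its centralizer is not almost stable, by (ii). The map
\[
z'\mapsto(h_kz'_kh_{k+1}^{-1})_k
\]
is a homeomorphism of $P$ onto the corresponding product for $g$. It respects the relation \eqref{action} and sends $z$ to the identity sequence. By Lemma~\ref{meager} applied to $g$, the class of $z$ is meager.

So all classes of $\sim$ are meager. Analytic sets have the Baire property, so $\sim$ is meager in $P\times P$ by the Kuratowski--Ulam theorem \cite[8.41]{K}. Mycielski's theorem \cite[19.1]{K} gives a Cantor set of pairwise inequivalent points. Since $P$ has at most continuum many points, (iii) follows.
\end{proof}

\section{Trees and an extension problem}\label{trees}

We now encode a tree in an extension problem for functions of two variables. As in \cite{FRW,FG}, solutions will come from branches. We write $\|\cdot\|_k$ for the $C^k$ norm, and $A_k$ for constants depending only on $k$.

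\begin{Lem}\label{flat}
Let $O$ be a relatively compact open subset of a manifold, and let $\mathcal B\subset C^\infty(O)$ be bounded in the Fr\'echet topology. There is a smooth function $\rho$, positive on $O$ and zero elsewhere, such that $\rho b$ extended by zero is smooth and depends continuously on $b\in\mathcal B$.
\end{Lem}

\begin{proof}
Take nonnegative $\rho_i\in C_c^\infty(O)$ without a common zero in $O$. Put $\rho:=\sum\varepsilon_i\rho_i$, where $\varepsilon_i>0$ and $\varepsilon_i\|\rho_ib\|_i\le2^{-i}$ for all $b\in\mathcal B\cup\{1\}$.
\end{proof}

\subsection{The rectangles}
We work on the cylinder $N:=(\R/2\Z)\times\R$ with coordinates $(x,y)$. Let $E:=\{y=0\}$. Put
\[
y_n:=2^{-n}\ \ (n\ge0),\qquad \delta_0:=1,\qquad \delta_n:=10^{-n!}\ \ (n\ge1).
\]
For each binary word $v$ of length $|v|=n$ we define a closed interval $I_v$ of length $\delta_n$. Start from $I_\emptyset:=[0,1]$, and let $I_{v0}$ and $I_{v1}$ be the initial and final subintervals of $I_v$ of length $\delta_{n+1}$. Let $G_v$ be the open interval between them. Distinct intervals of level $n\ge1$ are at distance at least $\delta_{n-1}/3$.

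By a {\em rectangle} we mean one of the disjoint open sets
\[
R_v:=G_v\times(0,y_{|v|+1}),\qquad R_*:=(1,2)\times(0,1).
\]
Their bottom edges are dense in $E$. Let $O$ be the union of all rectangles. Fix a smooth function $\sigma$ on $(1,2)$ equal to $1$ on $(1,\frac54]$ and to $0$ on $[\frac74,2)$. Define $\varphi\in C^\infty(O)$ by $\varphi:=\sigma(x)$ on $R_*$ and $\varphi:=0$ on each $R_v$.

\subsection{The weight}
Given a tree $T$, let $T^+$ be its union with the tree of all strictly decreasing sequences, including the empty one. Then $T^+$ has the same branches as $T$ and contains sequences of every length. Write a binary word as
\[
v=0^{i_1}1\,0^{i_2}1\cdots0^{i_m}1\,0^j,
\]
and let $\kappa(v)\ge1$ be the number of initial segments of $(i_1,\dots,i_m)$ that belong to $T^+$. For $\omega\in\{0,1\}^\N$, let $\omega|n$ be its initial word of length $n$. The sequence $\kappa(\omega|n)$ is nondecreasing; denote its limit by $\kappa(\omega)$. The values $\kappa(\omega)$ are unbounded for every $T$, and the value $\infty$ is attained if and only if $T$ is ill-founded.

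Fix a smooth function $\beta\ge0$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. For $|v|=n\ge1$, let $m_v$ be the midpoint of $I_v$ and set
\[
b_v(x,y):=\beta\Big(\frac{10(x-m_v)}{\delta_{n-1}}\Big)\,\beta\Big(\frac{10(y-y_n)}{y_n}\Big),\qquad -\tfrac12\le x\le\tfrac32.
\]
Then $b_v=1$ on $I_v\times\{y_n\}$ and $\|b_v\|_k\le A_k\delta_{n-1}^{-k}$. On the support of $b_v$ we have $|x-m_v|<\delta_{n-1}/5$, and this range of $x$ meets no other interval of level $n$. Since $\delta_n=\delta_{n-1}^n$ for $n\ge2$,
\begin{equation}\label{sum}
\sum_{|v|\ge1}\delta_{|v|}\|b_v\|_k<\infty\quad\text{for every } k.
\end{equation}

Next we define cutoff functions. For each word $v$, let $\chi_v$ be a smooth function on $\R/2\Z$ as follows. On $[0,1]$ it equals $0$ to the left of $I_v$ and $1$ to the right of $I_v$. On $I_v$ it is a rescaled copy of a fixed smooth step, and on $(1,2)$ it equals $\sigma$. Thus $\|\chi_v\|_k\le A_k\delta_{|v|}^{-k}$. Choose a locally finite smooth partition of unity $(\lambda_n)_{n\ge0}$ on $(0,\infty)$ such that $\lambda_n=1$ for $|y-y_n|\le y_n/5$ and $\lambda_n=0$ for $y\le y_{n+1}$. Put
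\[
\chi_\omega(x,y):=\sum_n\lambda_n(y)\chi_{\omega|n}(x).
\]
These functions have only finitely many distinct restrictions to each compact subset of $\{0<y<2\}$. By Lemma~\ref{flat}, there is a smooth function $Y_0$ on $N$, positive for $0<y<2$ and zero elsewhere, such that every $Y_0\chi_\omega$ extends smoothly by zero. Finally, set
\[
Y=Y_T:=Y_0+\sum_{|v|\ge1}\delta_{|v|}^{\kappa(v)}b_v.
\]
By \eqref{sum}, $Y$ is smooth and depends continuously on $T$. It is positive on $O$ and vanishes for $y\le0$.

\begin{Pro}\label{ext}
\begin{enumerate}
\item[(i)] For every $k<\infty$ there is a compactly supported $C^k$ function $U$ on $N$ such that $U/Y-\varphi$ is constant on each rectangle. If $T$ is ill-founded, there is a smooth such function.
\item[(ii)] Let a real number $c_R$ be given for each rectangle $R$. Suppose that the function on $O$ equal to $(c_R+\varphi)Y$ on each $R$ agrees, near every point of $E$, with a smooth function defined in a neighborhood of that point. Then $T$ is ill-founded.
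\end{enumerate}
\end{Pro}

\begin{proof}
For $\omega\in\{0,1\}^\N$, let $U:=\chi_\omega Y$, extended by zero. On $R_*$ we have $\chi_\omega=\varphi$. On $R_v$ only the terms with $n>|v|$ contribute to $\chi_\omega$. For these $n$, the intervals $I_{\omega|n}$ all lie on the same side of $G_v$, so $\chi_\omega$ is constant on $R_v$. Hence $U/Y-\varphi$ is constant on each rectangle.

Since $\lambda_n=1$ on the support of $b_v$ when $|v|=n$, we have
\[
U=\chi_\omega Y_0+\sum_{n\ge1}\sum_{|v|=n}\delta_n^{\kappa(v)}\chi_{\omega|n}b_v.
\]
If $v\ne\omega|n$, then $\chi_{\omega|n}b_v$ is either $0$ or $b_v$. By \eqref{sum}, these terms have a smooth sum. The term with $v=\omega|n$ has $C^k$ norm at most $A_k\delta_n^{\kappa(v)-k}$. So $U$ is $C^k$ whenever $\kappa(\omega)>k$, which proves (i).

For (ii), consider the two rectangles whose bottom edges are adjacent to $I_v$ (both are $R_*$ if $v=\emptyset$). They have height at least $y_{|v|}$. Let $l_v$ and $r_v$ be the constant values of $c_R+\varphi$ on them immediately to the left and to the right of $I_v$. The differences $\Delta_v:=r_v-l_v$ satisfy
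\[
\Delta_\emptyset=1,\qquad\Delta_v=\Delta_{v0}+\Delta_{v1}.
\]
Hence there is $\omega$ with $\Delta_{\omega|n}\ge2^{-n}$ for all $n$. We claim that $\kappa(\omega)=\infty$.

Suppose instead that $\kappa(\omega)=K<\infty$. Let $p\in E$ be the point to which the intervals $I_{\omega|n}\times\{0\}$ shrink. Let $U$ be the smooth function given near $p$, restricted to a neighborhood on which all its derivatives are bounded. Take $n$ large, and write $v=\omega|n$ and $I_v=[a,b]$. By continuity, along the line $y=y_n$ we have $U=l_vY$ on a left neighborhood of $a$, and $U=r_vY$ at $b$.

Since $Y\ge\delta_n^K$ on $I_v\times\{y_n\}$, we get $|l_v|\le\|U\|_0\,\delta_n^{-K}$. On the same line, $U-l_vY$ vanishes to infinite order at $a$. Taylor's formula therefore gives, for every $k$,
\[
2^{-n}\delta_n^K\le\Delta_vY(b,y_n)\le\big(\|U\|_k+|l_v|\,\|Y\|_k\big)\delta_n^k\le B_k\delta_n^{k-K},
\]
with $B_k$ independent of $n$. For $k=2K+1$ this says that $2^{-n}\le B_k\delta_n$ for all large $n$, which is false. So $\kappa(\omega)=\infty$ and $T$ is ill-founded.
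\end{proof}

\section{Smooth conjugacy is not Borel}\label{proofA}

Write $\T^m$ for the $m$-torus and $\PP^1=\R\cup\{\infty\}$. The manifold $\R\times\T^{d-1}$ embeds as an open subset of $\R^d$. For $d\ge3$ we may therefore regard
\[
N\times\PP^1\times\T^{d-3},\quad\text{with coordinates } (p,u,w),
\]
as an open subset of $M$. The vector fields $\partial_u$ and $u\partial_u$ are smooth on $\PP^1$.

Let $V_0$ be the vector field on $O$ given on each rectangle $R$ by $V_0(p):=p_R-p$, where $p_R$ is the center of $R$. As $T$ varies, the components of $V_0$ and the derivatives $V_0(\log Y_T)$ and $Y_TV_0(\varphi)$ form a compact subset of $C^\infty(O)$. Let $\rho$ be given by Lemma~\ref{flat} for this set, and put $V:=\rho V_0$. Then
\[
\xi_T:=V+V(\log Y)\,u\partial_u,\qquad \eta_T:=\xi_T+Y\,V(\varphi)\,\partial_u
\]
extend by zero to smooth vector fields on $M$ that depend continuously on $T$. Let $f_T$ and $g_T$ be their time-one maps.

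Both fields vanish outside $\Omega:=O\times\PP^1\times\T^{d-3}$. The components of $\Omega$ are the sets $\Omega_R$ lying over the rectangles $R$. On $\Omega$, each field takes the form $(V,0,0)$: the field $\xi_T$ in the coordinates $(p,u/Y,w)$, and the field $\eta_T$ in the coordinates $(p,u/Y-\varphi,w)$.

For $c\in\PP^1$ and $w_0\in\T^{d-3}$, call the sets
\[
\{p\in R,\ u=cY,\ w=w_0\}\quad\text{and}\quad\{p\in R,\ u=(c+\varphi)Y,\ w=w_0\}
\]
the {\em plaques} of $f_T$ and of $g_T$ respectively. For $c=\infty$ the equation means $u=\infty$. Every trajectory of $V$ in $R$ converges to $p_R$. Hence the plaques of either map are exactly those stable sets of its fixed points that contain more than one point. Consequently, any conjugacy from $f_T$ to $g_T$ maps plaques onto plaques, preserves $\Omega$, and permutes the sets $\Omega_R$.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $U$ be a $C^k$ function as in Proposition~\ref{ext}(i). Then
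\[
h(p,u,w):=(p,u+U(p),w)
\]
extends by the identity to an element of $D^k$ preserving $\Omega$. In the two coordinate systems above, $h$ acts on each $\Omega_R$ by adding a constant to the second coordinate. So it conjugates the flow of $\xi_T$ to that of $\eta_T$. Thus these flows, and hence $f_T$ and $g_T$, are conjugate of all finite orders. They are smoothly conjugate if $T$ is ill-founded.

Conversely, let $h$ be a smooth conjugacy from $f_T$ to $g_T$. Choose a plaque of $g_T$ over $R_*$ with parameter $c=0$. Its preimage under $h$ is a plaque of $f_T$, with some parameters $(c_0,w_0)$. Let
\[
S_0:=\{p\in N,\ u=c_0Y(p),\ w=w_0\},\qquad S:=h(S_0).
\]
The set $S_0$ is a smooth embedded surface. It meets each $\Omega_R$ in exactly one plaque of $f_T$ and contains the closure of $S_0\cap\Omega$. Therefore $S$ has the same properties with respect to $g_T$. Let $(c_R,w_R)$ be the parameters of the plaque $S\cap\Omega_R$, so that $c_{R_*}=0$. We check that the numbers $c_R$ satisfy the hypothesis of Proposition~\ref{ext}(ii).

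Both $Y$ and $dY$ vanish on $E$. Hence, over the bottom edge of $R$, the closure of $S\cap\Omega_R$ has $u=0$ if $c_R$ is finite, and $u=\infty$ otherwise. At these points the tangent plane of $S$ is spanned by $\partial_x$ and $\partial_y$.

Now let $p\in E$. Since the bottom edges are dense in $E$, compactness gives a point of $S$ over $p$ with $u\in\{0,\infty\}$ and with this same tangent plane. So $S$ contains the graph of a smooth map
\[
(U_p,W_p)\colon N_p\to\PP^1\times\T^{d-3}
\]
on an open neighborhood $N_p$ of $p$ in $N$. We shrink $N_p$ so that $U_p$ omits $\infty$ if $U_p(p)=0$, and omits $0$ if $U_p(p)=\infty$. The part of this graph over a rectangle $R$ lies in $S\cap\Omega_R$. Thus
\begin{equation}\label{graph}
U_p=(c_R+\varphi)Y\quad\text{on } N_p\cap R.
\end{equation}

Consider the rectangles whose bottom edges meet $N_p$. By \eqref{graph}, they all have finite $c_R$ if $U_p(p)=0$, and they all have infinite $c_R$ if $U_p(p)=\infty$. It follows that $p\mapsto U_p(p)$ is locally constant on $E$. Since $E$ is connected and $c_{R_*}=0$, all $c_R$ are finite and all $U_p$ are real-valued. By \eqref{graph} and Proposition~\ref{ext}(ii), $T$ is ill-founded.

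This proves the theorem for diffeomorphisms. It also proves it for the fields $\xi_T$ and $\eta_T$, because a conjugacy of flows conjugates their time-one maps.
\end{proof}

\section{A finite order class that splits, on every manifold}\label{example}

Put $x_j:=1/(j+1)$ for $j\ge0$, and $L_j:=(x_j,x_{j-1})$ for $j\ge1$. By Lemma~\ref{flat}, there is a smooth function $a$ on $\R$, supported in $[0,1]$, that is positive on each $L_j$ and has a zero of order exactly $2j$ at $x_j$ for each $j\ge1$. Let $\psi^t$ be the flow of $a(x)\partial_x$. For $j\ge1$,
\begin{equation}\label{jet}
\psi^t(x)=x+t\,a_j(x-x_j)^{2j}+O(|x-x_j|^{2j+1}),\qquad a_j>0.
\end{equation}
Regard $\R\times\T^{d-1}$ as an open subset of $M$. Let $\xi$ be the field $a(x)\partial_x$ extended by zero, and let $f$ be its time-one map.

We use Kopell's lemma \cite[Theorem 4.1.1]{N}. It concerns a $C^2$ diffeomorphism of a half-open interval without interior fixed points, and states that a $C^1$ diffeomorphism which commutes with it and fixes an interior point is the identity.

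\begin{Pro}\label{ex}
The finite order classes of $f$ and of $\xi$ each contain continuum many smooth classes.
\end{Pro}

\begin{proof}
As $t\to\pm\infty$, the map $\psi^t$ sends an arbitrarily short subinterval of $L_j$ onto one half of $L_j$. So there is $s_j>0$ such that $\sup_{L_j}(\psi^t)'\ge j$ whenever $|t|\ge s_j$. Put $\tau_j:=s_j+s_{j+1}$. Let $z_j$ be equal to $\psi^{\tau_j}$ on $[x_j,\infty)$ and to the identity on $(-\infty,x_j]$. By \eqref{jet}, it is a $C^{2j-1}$ diffeomorphism. Acting on the coordinate $x$, it defines an element of $D^j$ that commutes with the flow of $\xi$.

Let $p_k:=z_1\cdots z_{k-1}$, and let $Z^k$ be the $C^k$ centralizer of $f$. It contains that of $\xi$. By Theorem~\ref{main}, it therefore suffices for both claims to show that $\bigcap_kp_kZ^k=\emptyset$. Suppose $c$ lies in this intersection.

The map $c$ permutes the components $L_j\times\T^{d-1}$ of the set of non-fixed points of $f$. Their closures meet only for consecutive $j$, so $c$ preserves each component. Each segment $L_j\times\{w\}$ consists of the non-fixed points whose forward orbits converge to $(x_{j-1},w)$. So $c$ maps such segments to such segments. By continuity, it maps $[0,1]\times\{w\}$ onto some $[0,1]\times\{w'\}$.

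Fixing $w$, we obtain a $C^1$ diffeomorphism $\gamma$ of $[0,1]$ that commutes with $\psi^1$ and preserves each $L_j$. Moreover, $p_k^{-1}\gamma$ is $C^k$ for every $k$. Since the flow is transitive on $L_j$, Kopell's lemma gives $\gamma=\psi^{t_j}$ on $L_j$ for some $t_j\in\R$. Take $k\ge2j$ and compare the one-sided derivatives of order $2j$ of $p_k^{-1}\gamma$ at $x_j$. By \eqref{jet}, this gives
\[
t_j-t_{j+1}=\tau_j=s_j+s_{j+1}.
\]
Hence for every $j$ we have $|t_j|\ge s_j$ or $|t_{j+1}|\ge s_{j+1}$. So $\gamma'$ is unbounded on $[0,1]$, a contradiction.
\end{proof}

\begin{thebibliography}{FRW}
\bibitem[F]{F} M. Foreman, {\em The complexity of the structure and classification of dynamical systems}, arXiv:2203.10655.
\bibitem[FG]{FG} M. Foreman and A. Gorodetski, {\em Anti-classification results for smooth dynamical systems}, arXiv:2206.09322.
\bibitem[FRW]{FRW} M. Foreman, D. Rudolph and B. Weiss, {\em The conjugacy problem in ergodic theory}, Ann. of Math. {\bf 173} (2011), 1529--1586.
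\bibitem[H]{H} M. W. Hirsch, {\em Differential Topology}, Springer, 1976.
\bibitem[K]{K} A. S. Kechris, {\em Classical Descriptive Set Theory}, Springer, 1995.
\bibitem[L]{L} R. de la Llave, {\em Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. {\bf 150} (1992), 289--320.
\bibitem[MM]{MM} C. A. McGibbon and J. M. M{\o}ller, {\em On spaces with the same $n$-type for all $n$}, Topology {\bf 31} (1992), 177--201.
\bibitem[N]{N} A. Navas, {\em Groups of Circle Diffeomorphisms}, University of Chicago Press, 2011.
\bibitem[P]{P} V. P. Palamodov, {\em The projective limit functor in the category of linear topological spaces}, Math. USSR-Sb. {\bf 4} (1968), 529--559.
\bibitem[T]{T} F. Takens, {\em Partially hyperbolic fixed points}, Topology {\bf 10} (1971), 133--147.
\bibitem[W]{W} C. Wilkerson, {\em Classification of spaces of the same $n$-type for all $n$}, Proc. Amer. Math. Soc. {\bf 60} (1976), 279--285.
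\bibitem[Z]{Z} D. Zaitsev, {\em Formal and finite order equivalences}, Math. Z. {\bf 269} (2011), 687--696.
\end{thebibliography}

\end{document}
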